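\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator*{\av}{av}

\title{Generic Hyperbolicity of Projective Varieties with
Acylindrically Hyperbolic Fundamental Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

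\begin{document}
\maketitle
\begin{abstract}
We prove that a smooth complex projective variety has positive definite
Kobayashi--Royden metric at almost every point if its fundamental group
has a generically large acylindrically hyperbolic quotient. This is an
almost everywhere form of Lang's conjecture, in every dimension and with
no assumption of linearity or asphericity. The proof rests on a
structure theorem for arbitrary Galois covers of projective manifolds:
where the bounded plurisubharmonic functions attain their maximal rank,
their generic joint level sets are made of closed complex analytic
subvarieties. For an acylindrically hyperbolic deck group, a product
set estimate shows that these subvarieties are compact, so they are the
fibers of the Shafarevich map.
\end{abstract}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth connected complex projective variety of dimension
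$n$, let $\Gamma$ be a quotient of $\pi_1(X)$, and let $M\to X$ be the
Galois cover with group $\Gamma$. The \emph{Shafarevich dimension}
$d(M)$ is the least codimension of a compact irreducible analytic subset
through a very general point of $M$ \cite{campana1994,kollar}. The
quotient is \emph{generically large} if $d(M)=n$. Write $\kappa_X$ for
the Kobayashi--Royden pseudometric of $X$. Our main result is the
following.

\begin{theorem}\label{thm:main}
Suppose that $\Gamma$ is acylindrically hyperbolic.
\begin{enumerate}[label=(\roman*)]
\item If $\Gamma$ is generically large, then for almost every $x\in X$
there is $c(x)>0$ such that
\[
 \kappa_X(x,v)\ge c(x)|v|\qquad(v\in T_xX).
\]
Moreover $M$ carries a bounded plurisubharmonic function whose Levi form
has positive definite absolutely continuous part almost everywhere.
\item In general, $\kappa_X(x,\cdot)\not\equiv0$ for all $x$ in a set
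of positive measure.
\end{enumerate}
\end{theorem}

Acylindrically hyperbolic groups include the non-elementary hyperbolic
and relatively hyperbolic groups, most mapping class groups, and
$\operatorname{Out}(F_k)$ for $k\ge2$ \cite{osin}. Such a group may have
property~(T) and no infinite linear quotient.

Most of the proof applies to every group. Let $\PP$ be the cone of
bounded plurisubharmonic (psh) functions on $M$. At almost every
$y\in M$ their differentials have a common kernel $K_y$, a priori a real
subspace of $T_yM$; see Definition~\ref{def:kernel}.

\begin{theorem}\label{thm:structure}
For every Galois cover $M\to X$, the subspace $K_y$ is complex for
almost every $y$. Let $e(M)$ be the essential supremum of its complex
codimension, and let $\mathcal U\subset\PP$ be countable. Almost every
$y$ with $\codim K_y=e(M)$ lies on a closed irreducible analytic subset
of $M$, of codimension $e(M)$, on which every member of $\mathcal U$ is
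constant. If $\Gamma$ is acylindrically hyperbolic, then $e(M)=d(M)$.
\end{theorem}

The first assertion is global. On a flat disc bundle over an elliptic
curve, with holonomy an infinite group of rotations, every bounded psh
function is radial. On an infinite cyclic cover of a simple abelian
surface, every psh function depends on one real variable. Thus neither
cocompactness nor boundedness can be dropped.

\medskip\noindent\textbf{Previous work.}
Campana conjectured that specialness is equivalent both to the vanishing
of the Kobayashi pseudodistance and to the existence of a dense entire
curve, and that it forces $\pi_1(X)$ to be virtually abelian
\cite{campana2004}. The last prediction is now a theorem \cite{openai},
and Jiang--Li proved its two-step nilpotent version for quasi-projective
varieties \cite{jiangli}. The analytic half of the picture asks that a
big fundamental group make the variety hyperbolic; see the survey
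\cite{deng}.

This is known when the group provides some extra structure. Linear
representations were treated by Yamanoi \cite{yamanoi} and
Cadorel--Deng--Yamanoi \cite{cdy}. K\"ahler classes, and big and nef
classes, with a bounded primitive on $M$ were treated by Gromov
\cite{gromov} and Bei--Diverio--Eyssidieux--Trapani \cite{bdet}. For
surfaces, Guo--Hou--Xie have proved the Green--Griffiths--Lang conjecture
\cite{ghx}. These results confine entire curves to a proper algebraic
subset. Theorem~\ref{thm:main} needs no representation, no cohomology
class and no bound on the dimension, but its exceptional set is only
shown to have measure zero. We do not prove that it is algebraic, and we
do not exclude Zariski dense entire curves. On general complex
manifolds, the sets on which bounded psh functions are constant have been
studied as pseudoconcave sets \cite{ps}; they need not be analytic.

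Several of our tools adapt known ideas. Determinants of restriction
operators are used as energies by Berman--Boucksom \cite{bb}. Moving a
generic base point goes back to Ein--K\"uchle--Lazarsfeld \cite{ekl}.
Lemma~\ref{lem:conjugate} is modeled on the eigenvalue-weighted curvature
identities of Hermitian--Einstein theory \cite{simpson}.
Lemma~\ref{lem:product} uses the projections of
Bestvina--Bromberg--Fujiwara \cite{bbf} and is related to the product set
estimates of \cite{ds,fs}.

\medskip\noindent\textbf{Sketch of proof.}\par

\smallskip\noindent\emph{An almost constant determinant.}
Restrict the $L^2$ sections of an ample line bundle on $M$ to a ball of
radius $e^{-\tau}$ centered at $x$. The logarithm of a suitable Fredholm
determinant of this restriction is psh in $x$ and invariant under
$\Gamma$. A change of coordinates alters it by a relative error
$O(1/\tau)$. Since $X$ is compact, it is nearly constant and has small
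Laplacian.

\smallskip\noindent\emph{The kernel is complex.}
The gradient of this function is an average of covectors that nearly lie
in the cone spanned by the differentials of members of $\PP$. Its
smallness shows that the cone is a linear space. The smallness of the
Laplacian shows that this space is complex.

\smallskip\noindent\emph{Analytic leaves.}
Generic joint level sets of $2e(M)$ members of $\PP$ are then closed
rectifiable currents with complex tangent planes, hence holomorphic
chains. If they are points, a Schwarz lemma bounds the derivatives of all
discs through almost every point.

\smallskip\noindent\emph{Compactness of the leaves.}
Let $u$ be the extremal function of a fixed relatively compact open set.
Counting jets and using product growth in $\Gamma$, we show that
$u\le-\varepsilon$ holds on only polynomially many translates of that
set. By Skoda's integrability theorem and the Borel--Cantelli lemma, a
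generic leaf meets finitely many translates.

\section{Differentials of bounded plurisubharmonic functions}

In this section $\Gamma$ is arbitrary. We prove that the differentials of
bounded psh functions generate, as a closed convex cone, a complex linear
space.

We use the standard compactness properties of psh and quasi-psh functions
\cite{hormander,gz}. In particular, if a sequence with Levi forms
uniformly bounded below converges in $L^1_{\rm loc}$, then so do its
gradients. The complex structure is denoted by $J$, and $\av$ denotes an
average.

\begin{definition}\label{def:kernel}
Fix a countable subset $\PP_0\subset\PP$ that is dense in
$L^1_{\rm loc}$. For almost every $y\in M$, put
\[
 C_y=\{\xi\in T_yM:du(\xi)\ge0\text{ for all }u\in\PP_0\},
 \qquad K_y=C_y\cap(-C_y).
\]
\end{definition}

Every $u\in\PP$ satisfies $du\ge0$ on $C_y$ for almost every $y$. Hence,
up to null sets, these objects do not depend on $\PP_0$.

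\begin{theorem}\label{thm:complex}
For almost every $y\in M$, one has $C_y=K_y=JK_y$.
\end{theorem}

\subsection{Determinants on small balls}

Fix a very ample line bundle $L$ on $X$ with a metric of positive
curvature $\omega$. Let $H_k$ be the Hilbert space of $L^2$ holomorphic
sections of $L^k$ on $M$. After replacing $L$ by a power, the following
hold, with constants depending on $k\ge1$.
\begin{enumerate}[label=(H\arabic*)]
\item For $s\in H_k$ and $y\in M$, one has
$\sum_{\gamma\in\Gamma}|s(\gamma y)|^2\le C\|s\|^2$.
\item For $v\in\PP$ with $v\le0$ and $y\in M$, some $s\in H_k$ satisfies
$\int_M|s|^2e^{-v}\le1$ and $|s(y)|^2\ge ce^{v(y)}$.
\item If $k$ is large and $(\sigma_a)$ is a basis of $H^0(X,L)$, then
every $s\in H_{k+1}$ equals $\sum\sigma_as_a$ with $s_a\in H_k$ and
$\|s_a\|\le C\|s\|$.
\end{enumerate}
The first is the mean value inequality. The second follows from the local
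Ohsawa--Takegoshi theorem and H\"ormander's estimate on the complete
K\"ahler manifold $M$. The third is H\"ormander's estimate for the kernel
of $H^0(X,L)\otimes L^k\to L^{k+1}$; see \cite[Chapter~VIII]{demailly}.
Fix $k$ as in (H3), and put $H=H_k$ and $H'=H_{k+1}$.

Write $B_\rho$ for the ball of radius $\rho$ about the origin of $\CC^n$.
Choose finitely many charts of $X$, defined near $\overline B_4$ and
equipped with frames of $L$, such that the images of $B_1$ cover $X$.
Lift them to $M$ and regard sections as functions on them.

We use two large parameters $\tau$ and $A$, and put $r=e^{-\tau}$.
Constants, including those implied by $\lesssim$ and $O(\cdot)$, depend
on neither parameter unless indicated. The symbol $o(1)$ denotes a
quantity that tends to zero as $A\to\infty$ with $\tau$ fixed. We always
take $A$ large in terms of $\tau$. For $x\in B_3$, set
\[
 f(z)=-\frac1\tau\log\Bigl(1-\frac{|z|^2}{r^2}\Bigr),\qquad
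 q_x(s)=\int_{B_r}|s(x+z)|^2e^{-Af(z)}\,dz.
\]
For $\|s\|\le1$, put $b_s(\rho)=\sup_{B(x,\rho)}A^{-1}\log|s|^2$. This
is convex in $\log\rho$, and $b_s(1)\le o(1)$. For fixed $R>1$, we
therefore have
\begin{equation}\label{eq:three}
 b_s(Rr)\le(1-C_R/\tau)\,b_s(r/R)+o(1).
\end{equation}
The mean value inequality gives
\begin{equation}\label{eq:qb}
 b_s(r/4)-O(1/\tau)\le A^{-1}\log q_x(s)\le b_s(r).
\end{equation}

Let $e^{-A\ell_i(x)}$ be the eigenvalues of $q_x$ on $H$ in decreasing
order; for large $\tau$, one has $\ell_i\ge0$. Let $e^{-d_i(x)}$ be
the eigenvalues of the unweighted form $\int_{B_r}|s(x+z)|^2dz$, which
does not depend on $A$. By \eqref{eq:three}, \eqref{eq:qb} and the
min--max principle,
\begin{equation}\label{eq:depth}
 \ell_i=(1+O(1/\tau))\,d_i/A+O(1/\tau).
\end{equation}
Put $N(A)=\sup\sum_i(A-d_i(x))_+$, where the supremum is over all charts
and all $x\in B_3$. Taylor expansion gives $d_i\ge ci^{1/n}$ for large
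$i$, and (H2) gives $d_1<\infty$. Thus $A/2\le N(A)\le C_\tau A^{n+1}$
for large $A$, and there are arbitrarily large $A$ with
\begin{equation}\label{eq:doubling}
 N(8A)\le64^{n+2}N(A/8).
\end{equation}
We use only such $A$, and write $N=N(A)$. Then
\begin{equation}\label{eq:rank}
 \#\{i:\ell_i\le2\}\lesssim N/A,\qquad
 \sum_{\ell_i>2}e^{A(1-\ell_i)}=o(1).
\end{equation}
By (H3) and min--max, \eqref{eq:rank} also holds for the eigenvalues of
$q_x$ on $H'$, with the same $N$. For $0\le\lambda\le1$, define
\begin{equation}\label{eq:E}
 E(x,\lambda)=\frac1N\log\det\nolimits_H(1+e^{\lambda A}q_x)
 =\frac AN\sum_i(\lambda-\ell_i(x))_++o(1).
\end{equation}
Define $E'$ in the same way on $H'$. Both are convex and nondecreasing
in $\lambda$. By \eqref{eq:rank}, they are uniformly bounded and
uniformly Lipschitz in $\lambda$. They do not depend on the lifts of the
charts, because $\Gamma$ acts unitarily on $H$ and $H'$.

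Let $\mathcal F$ be the Bergman space of $B_r$ with weight $e^{-Af}$.
The Hilbert--Schmidt operator $R_x:s\mapsto s(x+\cdot)$ from $H$ to
$\mathcal F$ is holomorphic in $x$, and $q_x=R_x^*R_x$. Put
$P=e^{\lambda A}R_xR_x^*(1+e^{\lambda A}R_xR_x^*)^{-1}$. Let $D$ be
the complex derivative along a constant vector $\eta$. The derivative of
$R_x$ along $\eta$ is $DR_x$, so differentiating twice gives
\begin{equation}\label{eq:curvature}
 \partial_\eta\bar\partial_\eta E(x,\lambda)
 =N^{-1}\bigl\|(1-P)^{1/2}DP^{1/2}\bigr\|_{\rm HS}^2.
\end{equation}
In particular $E(\cdot,\lambda)$ is psh. The same formula holds for $E'$.

\begin{lemma}\label{lem:flat}
Let $E_*(\lambda)$ be the supremum of $E(x,\lambda)$ over all charts and
all $x\in B_3$. In every chart, uniformly in $\lambda$,
\[
 \int_{B_2}\bigl(|E-E_*|+|d_xE|+\Delta_xE\bigr)\,dx\lesssim1/\tau.
\]
The same holds for $E'$.
\end{lemma}

\begin{proof}
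If a point lies in two charts, its two balls of radius $r$ are comparable
within a fixed ratio $R$. By \eqref{eq:three}, \eqref{eq:qb} and
min--max, the two values of $\ell_i$ differ by $O((1+\ell_i)/\tau)$.
By \eqref{eq:rank} and \eqref{eq:E}, the two values of $E$ differ by
$O(1/\tau)$.

Consequently $E_*-E\lesssim1/\tau$ at some point of $B_1$ in some chart.
The function $E_*-E$ is nonnegative and superharmonic on $B_3$, so its
integral over $B_{5/2}$ is $O(1/\tau)$. It is then $O(1/\tau)$ at a point
of each overlapping unit ball. Since $X$ is connected and the atlas is
finite, the integral bound holds in every chart. For a superharmonic
function, it controls the gradient and the Laplacian in $L^1(B_2)$.
\end{proof}

\subsection{Moving the contact points}

We now work on $H'$ with $\lambda=1$. Put
\[
 h_x(s)=\|s\|^2+e^Aq_x(s),\qquad
 u_x(y)=\frac1A\log\sup_{s\in H'\setminus0}\frac{|s(y)|^2}{h_x(s)},
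\]
and, for $z\in B_r$,
\[
 g_x(z)=f(z)-1-u_x(x+z),\qquad \mu_x=\frac AN\,e^{-Ag_x(z)}dz.
\]
The measure $\mu_x$ is $A/N$ times the diagonal density of $P$, so its
mass is $O(1)$. It is concentrated where $u_x$ nearly touches the obstacle
$f(\cdot-x)-1$. Writing $q_x(s)=\int|s(y)|^2e^{-Af(y-x)}dy$ and
differentiating the weight, we obtain
\begin{equation}\label{eq:gradient}
 d_xE'(x,1)=\int df\,d\mu_x.
\end{equation}

The mean value inequality gives $g_x\ge-o(1)$, uniformly on compact
subsets of $B_r$. In particular $u_x\le-1+O(1/\tau)$ on $B(x,r/2)$, and
hence on $B(x,r)$ by \eqref{eq:three}. There is therefore a constant
$\rho_0<1$ such that $g_x\ge f/2$ for $|z|\ge\rho_0r$. It follows that
\begin{equation}\label{eq:edge}
 \int_{|z|>\rho_0r}\bigl(1+|df|^2+|\nabla^2f|\bigr)\,d\mu_x=o(1).
\end{equation}

\begin{lemma}\label{lem:contact}
Put $\overline g_x(z)=\av_{x'\in B(x,2r)}|g_{x'}(z)|$. Then
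\[
 \int_{B_1}\int_{|z|\le\rho_0r}\overline g_x\,d\mu_x\,dx
 \lesssim r^2/\tau.
\]
\end{lemma}

\begin{proof}
\emph{One circle.}
Let $x'$ run over the boundary of a complex affine disc
$\zeta\mapsto x(\zeta)$ centered at $x$. We claim that
\begin{equation}\label{eq:circle}
 \int\bigl(\av_{x'}g_{x'}-g_x\bigr)_+\,d\mu_x
 \le\av_{x'}E'(x',1)-E'(x,1).
\end{equation}
Exhaust $H'$ by finite-dimensional subspaces with no base point on the
closed chart. The functions $u_x$ and $E'$ of these subspaces increase
to those of $H'$. By Fatou's lemma, we may thus assume that $H'$ has
finite dimension.

The Wiener--Masani theorem \cite{wm} gives an invertible matrix
$W(\zeta)$, holomorphic in the disc and continuous on its closure, with
$h_{x(\zeta)}(s)=|W(\zeta)s|^2$ for $|\zeta|=1$. Write
$|W(0)s|^2=h_x(Ss,s)$, with $S$ self-adjoint for $h_x$. For a constant
vector $c$, the function $h_{x(\zeta)}(W(\zeta)^{-1}c)$ is subharmonic
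and equals $|c|^2$ on the circle. Hence $S\ge1$. Since $\log|\det W|$ is
harmonic,
\[
 \tr\log S=N\bigl(\av_{x'}E'(x',1)-E'(x,1)\bigr).
\]
Let $k_z$ be the $h_x$-unit vector in the direction of the reproducing
kernel at $x+z$. The functional $c\mapsto(W(\zeta)^{-1}c)(x(\zeta)+z)$
is holomorphic in $\zeta$, so the logarithm of its norm is subharmonic.
Together with Jensen's inequality, this gives
\[
 A\bigl(\av_{x'}u_{x'}(x'+z)-u_x(x+z)\bigr)
 \ge\log h_x(S^{-1}k_z,k_z)\ge-h_x((\log S)k_z,k_z).
\]
For every $s$, one has
$\int|h_x(s,k_z)|^2d\mu_x=(A/N)e^Aq_x(s)\le(A/N)h_x(s)$. Therefore
$\int h_x((\log S)k_z,k_z)\,d\mu_x\le(A/N)\tr\log S$, which proves
\eqref{eq:circle}.

\smallskip\noindent\emph{Averaging.}
The uniform measure on $B(x,2r)$ is an average of such circle measures.
On $|z|\le\rho_0r$ we have $|g_{x'}|\le g_{x'}+o(1)$, and
$\int(g_x)_+d\mu_x=o(1)$ by the definition of $\mu_x$. Finally,
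\[
 \int_{B_1}\Bigl(\av_{B(x,2r)}E'-E'(x)\Bigr)dx
 \lesssim r^2\int_{B_2}\Delta E'\lesssim r^2/\tau
\]
by Lemma~\ref{lem:flat}.
\end{proof}

\begin{lemma}\label{lem:momentum}
Let $\xi$ be a measurable vector field on $B_2$ with $|\xi|\le1$ and
$\xi(y)\in C_y$ almost everywhere. Put
$\overline\xi(x)=\av_{B(x,r/2)}\xi$. Then
\[
 \int_{B_1}\int\bigl(df(\overline\xi(x))\bigr)_-^2\,d\mu_x\,dx
 \lesssim1/\tau^2.
\]
\end{lemma}

\begin{proof}
\emph{Approximate monotonicity.}
Define $u_{x'}$ with the metric of $L^{k+1}$ in place of the frame. This
changes it by $O(1/A)$ in $C^1$ on the chart, and gives a function on all
of $M$. Its Levi form is at least $-O(1/A)\omega$, and by (H1) and (H2)
its values lie in $[-1-o(1),o(1)]$. Every limit of these functions as
$A\to\infty$ belongs to $\PP$. Convergence of gradients gives
\begin{equation}\label{eq:monotone}
 \sup_{x'}\int_{B_2}\bigl(du_{x'}(\xi)\bigr)_-\,dy=o(1).
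\end{equation}

\smallskip\noindent\emph{The gradient near a contact point.}
Put $\Lambda=(\tau r^2)^{-1}$ and $c_0=(1-\rho_0)/4$. Let
$|z|\le\rho_0r$ and $r^2\le\rho\le c_0r$. On $B(z,2\rho)$ we have
$|\nabla^2f|\lesssim\Lambda$, so
$g_{x'}+o(1)+C\Lambda(4\rho^2-|\cdot-z|^2)$ is nonnegative and
superharmonic there. The mean of its gradient over $B(z,\rho)$ is bounded
by a constant times its central value divided by $\rho$. Hence
\[
 \av_{|w|<\rho}\bigl|du_{x'}(x'+z+w)-df(z)\bigr|
 \lesssim|g_{x'}(z)|/\rho+\Lambda\rho+o(1).
\]
For $y\in B(x,r/2)$ and $|w|<\rho$, take $x'=y-z-w\in B(x,2r)$. Evaluate
both covectors on $\xi(y)$ and average over $y$ and $w$. With
\eqref{eq:monotone}, this yields
\[
 \bigl(df(z)(\overline\xi(x))\bigr)_-
 \lesssim\overline g_x(z)/\rho+\Lambda\rho+o(1).
\]
Take $\rho=r^2+(\overline g_x(z)/\Lambda)^{1/2}$ if this is at most
$c_0r$. Otherwise $\overline g_x(z)\gtrsim1/\tau$, and then
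$|df(z)|^2\lesssim\Lambda/\tau\lesssim\Lambda\overline g_x(z)$. In both
cases
\[
 \bigl(df(z)(\overline\xi(x))\bigr)_-^2
 \lesssim\Lambda\overline g_x(z)+1/\tau^2.
\]
Now integrate, using Lemma~\ref{lem:contact} and \eqref{eq:edge}.
\end{proof}

\begin{lemma}\label{lem:conjugate}
For $x\in B_1$ and every real vector $\eta$ with $|\eta|\le1$,
\[
 \int df(J\eta)^2\,d\mu_x\lesssim\int df(\eta)^2\,d\mu_x
 +\int_0^1\Delta_xE'(x,\lambda)\,d\lambda+o(1).
\]
\end{lemma}

\begin{proof}
Let $(a_i)$ be an orthonormal basis of $\mathcal F$ diagonalizing
$R_xR_x^*$, with eigenvalues $t_i\in[0,1]$. If $t_i>0$, then $a_i$ is
holomorphic near $\overline B_r$. Put
\[
 P_i(\lambda)=\frac{e^{\lambda A}t_i}{1+e^{\lambda A}t_i},\qquad
 p_i=P_i(1),\qquad D_{ji}=\langle Da_i,a_j\rangle\quad(t_i>0).
\]
Then $\mu_x=(A/N)\sum_ip_i|a_i|^2e^{-Af}dz$.

\smallskip\noindent\emph{Entries with $t_j\le t_i$.}
For these entries,
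\[
 A\int_0^1P_i(1-P_j)\,d\lambda\ge A\int_0^1P_i(1-P_i)\,d\lambda
 =P_i(1)-P_i(0)\ge p_i/3.
\]
By \eqref{eq:curvature},
\begin{equation}\label{eq:down}
 \sum_{t_j\le t_i}p_i|D_{ji}|^2
 \lesssim AN\int_0^1\Delta_xE'\,d\lambda.
\end{equation}

\smallskip\noindent\emph{The other entries.}
The weight vanishes to high order on $\partial B_r$. For $t_j>t_i>0$,
integration by parts along $\eta$ gives
\[
 D_{ji}+\overline{D_{ij}}=A\int df(\eta)\,a_i\overline{a_j}\,e^{-Af}dz.
\]
Since $p_i\le p_j$, the sum of $p_i|D_{ij}|^2$ over these pairs is
bounded by \eqref{eq:down}. Bessel's inequality controls the right side.
Thus
\[
 \frac1{AN}\sum_ip_i\|Da_i\|^2
 \lesssim\int_0^1\Delta_xE'\,d\lambda+\int df(\eta)^2\,d\mu_x.
\]

\smallskip\noindent\emph{Conclusion.}
Put $I_i=A^2\int|\partial_\eta f|^2|a_i|^2e^{-Af}dz$. Another integration
by parts gives
\[
 I_i\le A\int|\partial_\eta\bar\partial_\eta f|\,|a_i|^2e^{-Af}dz
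 +I_i^{1/2}\|Da_i\|.
\]
Absorb the factor $I_i^{1/2}$, multiply by $p_i/(AN)$, and sum. The first
term contributes $o(1)$ by \eqref{eq:edge}. The lemma follows from
$|df(J\eta)|\le2|\partial_\eta f|$.
\end{proof}

\subsection{Testing against a plurisubharmonic function}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
By measurable selection, it suffices to prove that $dv(\xi)=dv(J\xi)=0$
almost everywhere on $B_1$. Here the lifted chart is arbitrary, $\xi$ is
as in Lemma~\ref{lem:momentum}, and $v\in\PP$ satisfies $-1/2\le v\le0$.

\smallskip\noindent\emph{A second determinant.}
Cover $\overline B_2$ by finitely many closed balls of radius $r/10$.
Apply (H2), with weight $Av$, at a maximum point of $v$ in each of them.
A suitable linear combination of the resulting sections is a section
$t\in H_1$ with $\sup_M|t|\le1$ and
\[
 v(x)-o(1)\le b_t(r/4)\le b_t(r)\le v_r(x)+o(1)\qquad(x\in B_2),
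\]
where $v_r(x)=\sup_{B(x,2r)}v$. Put $q_x^t(s)=q_x(ts)$ for $s\in H$, and
\[
 E^t(x)=N^{-1}\log\det\nolimits_H(1+e^Aq_x^t).
\]
As before, $E^t$ is psh and $dE^t=\int df\,d\mu_x^t$, where
\[
 \mu_x^t=\frac AN\,e^{A(1-f(z))}
 \sup_{s\in H\setminus0}\frac{|ts(x+z)|^2}{\|s\|^2+e^Aq_x(ts)}\,dz.
\]
Multiplication by $t$ is a contraction from $H$ to $H'$. Hence
\begin{equation}\label{eq:domination}
 0\le\mu_x^t\le\mu_x.
\end{equation}

\smallskip\noindent\emph{Its limit.}
Clearly $q_x^t\le e^{A(v_r(x)+o(1))}q_x$. Conversely, let $\|s\|=1$ and
$q_x(s)\ge e^{-A}$. By \eqref{eq:three},
$b_s(2r)-b_s(r/4)\lesssim1/\tau$. The function
$b_s(2r)-A^{-1}\log|s|^2$ is nonnegative and superharmonic on $B(x,2r)$,
so its mean on $B(x,r/2)$ is $O(1/\tau)$. The same holds for $t$.
Jensen's inequality gives $q_x^t(s)\ge e^{A(v(x)-C/\tau)}q_x(s)$. By
min--max,
\[
 E(x,1+v(x))-O(1/\tau)\le E^t(x)\le E(x,1+v_r(x))+o(1).
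\]
Now let $\tau\to\infty$, with $A$ large in terms of $\tau$. Along a
subsequence, $E_*$ converges uniformly to a convex nondecreasing
Lipschitz function $\Theta$ on $[0,1]$. We have $\Theta(0)=0$ by
\eqref{eq:E}, and $\Theta(1/4)>0$ by \eqref{eq:depth} and
\eqref{eq:doubling}. Thus $\Theta$ is increasing and bi-Lipschitz on
$[1/2,1]$. Lemma~\ref{lem:flat} and the Lipschitz bound in $\lambda$ show
that $E^t\to\Theta(1+v)$ in $L^1(B_2)$. Since the functions $E^t$ are psh,
\begin{equation}\label{eq:limit}
 dE^t\longrightarrow d\bigl(\Theta(1+v)\bigr)\quad\text{in }L^1(B_1).
\end{equation}
Moreover $\overline\xi\to\xi$ boundedly and almost everywhere.

\smallskip\noindent\emph{The cone is linear.}
By \eqref{eq:gradient} and \eqref{eq:domination},
\[
 dE^t(\overline\xi)\le d_xE'(\overline\xi)
 +\int\bigl(df(\overline\xi)\bigr)_-\,d\mu_x.
\]
The right side tends to zero in $L^1(B_1)$ by Lemmas~\ref{lem:flat} and
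\ref{lem:momentum}. Hence \eqref{eq:limit} gives $dv(\xi)\le0$, and so
$dv(\xi)=0$. This proves $C_y=K_y$ almost everywhere on $M$.

\smallskip\noindent\emph{The kernel is complex.}
Lemma~\ref{lem:momentum} now applies to both $\xi$ and $-\xi$. With
Lemmas~\ref{lem:conjugate} and \ref{lem:flat}, it gives
\[
 \int_{B_1}\int df(J\overline\xi)^2\,d\mu_x\,dx\lesssim1/\tau.
\]
By \eqref{eq:domination}, $dE^t(J\overline\xi)\to0$ in $L^1(B_1)$.
Thus \eqref{eq:limit} gives $dv(J\xi)=0$.
\end{proof}

\section{Analytic leaves and the Kobayashi--Royden metric}

The group $\Gamma$ is still arbitrary. We integrate the distribution
$K$, show that full rank propagates to almost every point, and prove the
Schwarz lemma that will be applied in Section~\ref{sec:compact}.

\subsection{Slicing}

\begin{lemma}\label{lem:minors}
Let $u_1,\ldots,u_m$ be bounded psh functions on a ball, and let
$u_j^\nu$ be uniformly bounded smooth psh functions decreasing to $u_j$.
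Then $du_1^\nu\wedge\cdots\wedge du_m^\nu$ converges in $L^1_{\rm loc}$
to the pointwise product $du_1\wedge\cdots\wedge du_m$.
\end{lemma}

\begin{proof}
Expand the product by type. It suffices to show that every product
$\partial u_1^\nu\wedge\cdots\wedge\partial u_p^\nu$ is Cauchy in
$L^2_{\rm loc}$; the limit is then identified along a subsequence whose
gradients converge almost everywhere. We may assume that all functions
are nonnegative. For smooth nonnegative psh functions $w_j$ and a smooth
real function $w$,
\[
 |\partial w\wedge\partial w_2\wedge\cdots\wedge\partial w_p|^2\omega^n
 \le C\,dw\wedge d^cw\wedge dd^c(w_2^2)\wedge\cdots\wedge dd^c(w_p^2)
 \wedge\omega^{n-p}.
\]
Take $w=u_1^\nu-u_1^{\nu'}$, and let each $w_j$ be $u_j^\nu$ or
$u_j^{\nu'}$. Along increasing sequences $\nu,\nu'\to\infty$, the right
side tends weakly to zero by the Bedford--Taylor convergence theorem
\cite{bt}. Changing one factor at a time proves the lemma.
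\end{proof}

\begin{proposition}\label{prop:leaves}
Put $e=e(M)$, and let $\mathcal U\subset\PP$ be countable. Almost every
$y$ with $\codim K_y=e$ lies on a closed irreducible analytic subset of
codimension $e$ on which every member of $\mathcal U$ is constant.
\end{proposition}

\begin{proof}
The cases $e=0$ and $e=n$ are immediate. Otherwise, take
$\Phi=(u_1,\ldots,u_{2e})$ with $u_j\in\PP_0$, and put
$\Omega=du_1\wedge\cdots\wedge du_{2e}$. Up to a null set, countably many
sets $\{\Omega\ne0\}$ cover the locus $\codim K_y=e$, so we fix one.

Any $2e+1$ differentials of members of $\PP$ are linearly dependent
almost everywhere. Let $u\in\mathcal U\cup\{1\}$ and
$\chi\in C_c^\infty(\RR^{2e})$. By Lemma~\ref{lem:minors}, the form
$u\chi(\Phi)\Omega$ is locally integrable, and
\[
 d\bigl(u\chi(\Phi)\Omega\bigr)=\chi(\Phi)\,du\wedge\Omega=0.
\]
By Lusin approximation, $\{\Omega\ne0\}$ has a subset $Y$ of full measure
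which is a countable union of compact sets, on each of which $\Phi$ and
$d\Phi$ agree with a $C^1$ map and its differential. By
Theorem~\ref{thm:complex}, we may assume that $\ker d\Phi=K_y$ is complex
at every point of $Y$. Orient the rectifiable set
$S_a=Y\cap\Phi^{-1}(a)$ by $\Omega$. For a test form $\alpha$, the coarea
formula \cite{federer} gives
\[
 \int_Mu\chi(\Phi)\,\Omega\wedge\alpha
 =\int_{\RR^{2e}}\chi(a)\Bigl(\int_{S_a}u\alpha\Bigr)da.
\]
Apply this to the differentials of a countable dense set of test forms.
For almost every $a$, the current $[S_a]$ has locally finite mass, and
all the currents $u[S_a]$ are closed.

In particular $[S_a]$ is a closed locally rectifiable current of
bidimension $(n-e,n-e)$. By the theorem of Harvey--Shiffman and Alexander
\cite{hs,alexander}, every such current is a locally finite integral
combination of closed irreducible analytic sets $Z_j$. Since $u[S_a]$ is
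closed, $u$ is almost everywhere constant on each $Z_j$. Its pullback to
a resolution of $Z_j$ is psh, so it is constant everywhere on $Z_j$. By
the coarea formula, almost every point of $Y$ lies on one of these sets.
\end{proof}

\subsection{Propagation of full rank}

\begin{proposition}\label{prop:full}
If $e(M)=n$, then $K_y=0$ almost everywhere. Moreover, the Levi form of
some $\psi\in\PP$ has positive definite absolutely continuous part almost
everywhere.
\end{proposition}

\begin{proof}
Put $\psi=-1+\sum_{u\in\PP_0}c_ue^u$, with $c_u>0$ so small that
$-1\le\psi\le0$. Its Levi form dominates $\sum c_ue^udu\wedge d^cu$,
which is positive definite wherever $K_y=0$. It therefore suffices to
prove the first assertion. The hypothesis gives $(dd^c\psi)^n\ne0$.

Suppose that $K_y\ne0$ on a set of positive measure, and choose a
measurable unit vector $\xi(y)\in K_y$ there. Let $x\in B_1$ be a density
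point of this set at which $\xi$ is approximately continuous. Choose a
connected open set $U\Subset M$, containing the chart, with
$\int_U(dd^c\psi)^n>0$.

\smallskip\noindent\emph{An envelope.}
With $r=e^{-\tau}$ and $f$ as before, let $F$ equal
$\min(0,f(\cdot-x)-1)$ on $B(x,r)$ and zero elsewhere. For $\delta>0$,
let $\varphi_\delta$ be the largest $\delta\omega$-psh function below
$F$. The manifold $M$ has a smooth exhaustion with bounded gradient and
Hessian. A slowly varying function of it is $\delta\omega$-psh, has
compact support, takes values in $[-1,0]$, and equals $-1$ on $B(x,r)$.
Hence $-1\le\varphi_\delta\le0$, and $\varphi_\delta$ has compact support.

For small $\delta$, the three circles argument preceding \eqref{eq:edge}
puts the contact set $Z_\delta=\{\varphi_\delta=F<0\}$ inside
$B(x,\rho_1r)$, with $\rho_1<1$ independent of $\tau$. On
$\{\varphi_\delta<0\}$, the measure $(\delta\omega+dd^c\varphi_\delta)^n$
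is carried by $Z_\delta$ and is bounded there by
$(\delta\omega+dd^cF)^n$; see \cite{bt,gz}. Its mass is thus
$O((\tau r^2)^{-n}|Z_\delta|)$.

\smallskip\noindent\emph{The contact set is large.}
As $\delta\downarrow0$, the functions $\varphi_\delta$ decrease to some
$\varphi\in\PP$ with $\varphi\le-1/2$ on $B(x,r/2)$. The three circles
inequality and the maximum principle give $\varphi<-2c/\tau$ on
$\overline U$, with $c>0$ independent of $\tau$. The same holds for
$\varphi_\delta$ when $\delta$ is small. Put $\psi'=c(\psi-1)/\tau$.
Then $U\subset\{\varphi_\delta<\psi'\}\Subset M$, and the comparison
principle gives
\[
 (c/\tau)^n\int_U(dd^c\psi)^n
 \le\int_{\{\varphi_\delta<\psi'\}}(\delta\omega+dd^c\varphi_\delta)^n
 \lesssim(\tau r^2)^{-n}|Z_\delta|.
\]
The sets $Z_\delta$ decrease to a set $Z$ with $|Z|\gtrsim r^{2n}$ on
which $\varphi=F$.

At almost every $y\in Z$ we have $d\varphi(y)=df(y-x)$. As $f$ is radial,
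$y-x$ is orthogonal to $K_y$. By the choice of $x$, all of $Z$ except a
set of measure $o(r^{2n})$ lies within $o(r)$ of the hyperplane through
$x$ orthogonal to $\xi(x)$. As $r\to0$, this contradicts
$|Z|\gtrsim r^{2n}$.
\end{proof}

\subsection{A Schwarz lemma}

The functions in the next proposition need not be continuous, and the
discs may leave every neighborhood of their center on small sets.

\begin{proposition}\label{prop:schwarz}
Let $V\subset M$ be open, and let $\sigma:V\to B_2\subset\CC^d$ be proper
and holomorphic. Let $y\in\sigma^{-1}(0)$. Suppose that
$u_1,\ldots,u_m\in\PP$ satisfy
\[
 u_i(y)=0,\qquad u_i\le C|\sigma|\ \text{ on }\{|\sigma|\le1\},\qquad
 \min_iu_i\le-1\ \text{ on }\{|\sigma|=1\}.
\]
Then $|(\sigma\circ\phi)'(0)|$ is bounded uniformly over all holomorphic
maps $\phi:\DD\to M$ with $\phi(0)=y$.
\end{proposition}

\begin{proof}
Put $h(s)=\max_i\max_{|t|=s}u_i(\phi(t))$. This function is
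nondecreasing, convex in $\log s$, and uniformly bounded above; it tends
to zero with $s$. We shall find constants $\varepsilon,C_1>0$ such that
\begin{equation}\label{eq:claim}
 h(s)\le\varepsilon\quad\Longrightarrow\quad
 s|(\sigma\phi)'(0)|\le C_1,\qquad
 h(\theta s)\le C_1\theta\quad(0<\theta<1/100).
\end{equation}
Granting this, fix $\theta$ with $C_1\theta\le\varepsilon/2$, and let $s$
be the largest number in $(0,1/2]$ with $h(s)\le\varepsilon$. If $s<1/2$,
then $h(s)-h(\theta s)\ge\varepsilon/2$. Convexity gives
$h(1/2)\ge(\varepsilon/2)\log(1/2s)/\log(1/\theta)$. Thus $s$ is bounded
below, and the proposition follows.

\smallskip\noindent\emph{The exit set is thin.}
To prove \eqref{eq:claim}, rescale so that $s=1$. The set
$F=\phi^{-1}\{|\sigma|=1\}$ is closed and avoids a neighborhood of zero.
The function $\sum_i(\varepsilon-u_i\circ\phi)$ is nonnegative and
superharmonic on $\DD$. It is at least one on $F$ and equals
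$m\varepsilon$ at zero. For $j\ge1$, put
$F_j=F\cap\{2^{-j-1}\le|t|\le2^{-j}\}$. Comparison with the Green
equilibrium potential of $F_j$ gives
\[
 \frac{j\log2}{\log(2/\capa F_j)}\le m\varepsilon,
\]
where $\capa$ is logarithmic capacity. By Frostman's lemma, the
$\frac12$-dimensional Hausdorff content of $F_j$ is
$O((\capa F_j)^{1/2})$. For a small fixed $\varepsilon$, we can therefore
cover $F_j$ by finitely many discs $D$ meeting it, with radii $r_D$
satisfying
\[
 \sum_Dr_D^{1/2}\le2^{-4j}/100.
\]

\smallskip\noindent\emph{Cauchy's formula.}
Choose a circle about zero, of radius in $(1/4,1/2)$, avoiding all these
discs. Inside it, let $G$ be the component of zero in the complement of
the closed discs. Since $\sigma$ is proper, $\phi$ maps $\overline G$
into $\{|\sigma|\le1\}$. Hence, for $t\in G$,
\[
 \sigma\phi(t)=\frac t{2\pi i}\int_{\partial G}
 \frac{\sigma\phi(\zeta)\,d\zeta}{\zeta(\zeta-t)}.
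\]
Letting $t\to0$ bounds $(\sigma\phi)'(0)$. Given $\theta$, choose a
circle about zero, of radius in $[\theta,2\theta]$, at distance at least
$r_D^{1/2}$ from every $D$. Some ray from zero avoids all the discs, so
this circle lies in $G$. On it, the formula gives
$|\sigma\phi|\lesssim\theta$. Thus $h(\theta)\lesssim\theta$, which
proves \eqref{eq:claim}.
\end{proof}

\section{Compact leaves and the proof of the main theorem}\label{sec:compact}

From now on, $\Gamma$ is acylindrically hyperbolic. We prove a product
set estimate in $\Gamma$, deduce that the generic leaves of
Proposition~\ref{prop:leaves} are compact, and conclude.

\subsection{Growth of product sets}

\begin{lemma}\label{lem:product}
There are a finite set $G\subset\Gamma$ and a constant $c>0$ such that
\[
 |FGS|\ge c|F|^{1/3}|S|
\]
for all finite subsets $F,S\subset\Gamma$.
\end{lemma}

\begin{proof}
\emph{Projections.}
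Take a loxodromic element of a non-elementary acylindrical action on a
hyperbolic space, and let $E$ be the maximal virtually cyclic subgroup
containing it. For $h\notin E$, the group $E\cap hEh^{-1}$ is finite; fix
such an $h$. Give each left coset $Y$ of $E$ the translate of a word
metric on $E$. Closest point projection to the quasi-axes defines
nonempty sets $\pi_Y(a)\subset Y$, equivariantly in $Y$ and $a$, where
$a$ is an element of $\Gamma$ or a coset different from $Y$. Put
$d_Y(a,b)=\diam(\pi_Y(a)\cup\pi_Y(b))$. There is $\theta>0$ such that all
these sets have diameter at most $\theta$, and
\begin{equation}\label{eq:behrstock}
 \min\{d_Y(a,Z),d_Z(a,Y)\}\le\theta
\end{equation}
whenever $Y,Z,a$ are distinct; see \cite{bbf,dgo,osin}.

\smallskip\noindent\emph{Preparing the two sets.}
The map $\gamma\mapsto(\gamma E,\gamma hE)$ has fibers of bounded size.
Hence $F$ or $Fh$ contains elements $\gamma_1,\ldots,\gamma_q$, with
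$q\gtrsim|F|^{1/2}$, lying in distinct cosets $Y_i=\gamma_iE$. Apply
\eqref{eq:behrstock} to $E$ and $hE$. It shows that $S$ or $h^{-1}S$ has
a subset $S'$, with $|S'|\ge|S|/2$, whose projection to $E$ lies in a
bounded set $Q$ independent of $S$. Choose $e_1,e_2,e_3\in E$ such that
the sets $e_jQ$ are more than $20\theta$ apart, and put
$G=\{1,h\}\{e_1,e_2,e_3\}\{1,h^{-1}\}$.

For each $i$, choose two of the three sets $\gamma_ie_jQ$ at distance more
than $5\theta$ from $\pi_{Y_i}(1)$. Say that $Y_l\ne Y_i$ lies
\emph{behind} such a set if $\pi_{Y_i}(Y_l)$ is contained in its
$3\theta$-neighborhood. Of the two sets, let $Q_i=\gamma_ie_jQ$ be one
with the fewest cosets behind it, and let $n_i$ be their number. Put
$S_i=\gamma_ie_jS'\subset FGS$.

\smallskip\noindent\emph{Bounded overlap.}
Suppose that $y\in S_i\cap S_l$ with $i\ne l$. By \eqref{eq:behrstock},
we may assume $d_{Y_i}(y,Y_l)\le\theta$. Then $Y_l$ lies behind $Q_i$,
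and $d_{Y_i}(1,Y_l)>\theta$. Hence $d_{Y_l}(1,Y_i)\le\theta$. If $Y_m$
lies behind either of the two chosen subsets of $Y_l$, it follows that
$m\ne i$ and $d_{Y_l}(Y_m,Y_i)>\theta$. Thus
$d_{Y_i}(Y_m,Y_l)\le\theta$, and $Y_m$ lies behind $Q_i$. We conclude that
$n_i+1\ge2(n_l+1)$.

Each element therefore belongs to at most $1+\log_2q$ of the sets $S_i$.
This gives $|FGS|\ge q|S|/(2+2\log_2q)$, which implies the lemma.
\end{proof}

\subsection{Decay of the extremal function}

Fix a connected open set $B\Subset M$ that maps onto $X$, and a point
$o\in B$. Let $u_B$ be the largest nonpositive psh function on $M$ that
is at most $-1$ on $B$. Then $u_B\in\PP$, and $u_B=-1$ on $B$. Put
\[
 m(\gamma)=-\max_{\gamma\overline B}u_B.
\]
By the maximum principle, $0<m(\gamma)\le1$.

\begin{proposition}\label{prop:decay}
For $0<\varepsilon\le1$, one has
$\#\{\gamma:m(\gamma)\ge\varepsilon\}\le C\varepsilon^{-3(n+1)}$.
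\end{proposition}

\begin{proof}
By (H1) and (H2), the Bergman function
$\sup\{|s|^2:s\in H_1,\ \|s\|=1\}$ lies between positive constants $c_1$
and $C_1$. Put $C_0=\log(2C_1/c_1)$. For $A\ge C_0$, let $S_A$ be the set
of $\gamma\in\Gamma$ with the following property: every $\omega$-psh
function $\varphi\le0$ on $M$ with $\varphi\le-A$ on $B$ satisfies
$\varphi(\gamma o)\le-C_0$. These sets increase with $A$ and contain the
identity.

\smallskip\noindent\emph{Their size is polynomial.}
Let $H(A)\subset H_1$ consist of the sections that vanish to order at
least $C_2A$ at $o$. If $C_2$ is large, every unit vector $s\in H(A)$
satisfies $\log(|s|^2/C_1)\le-A$ on $B$. Otherwise, divide these functions
by $C_2A$ and let $C_2\to\infty$. A limit would be a nonpositive psh
function with a logarithmic pole at $o$ and with maximum zero on
$\overline B$, which is impossible.

For $\gamma\in S_A$, the Bergman function of $H(A)$ is therefore at most
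$c_1/2$ at $\gamma o$. That of $H(A)^\perp$ is at least $c_1/2$ there.
Summing over $\gamma$ and using (H1), we obtain
\[
 |S_A|\lesssim\dim H(A)^\perp\lesssim A^n.
\]
Thus $|S_A|/A^{n+1}\to0$. Choosing near maxima of this ratio on half-lines
gives arbitrarily large $A$ such that
\begin{equation}\label{eq:peaks}
 |S_{TA}|\le2T^{n+1}|S_A|\qquad\text{for every }T\ge1.
\end{equation}

\smallskip\noindent\emph{Translation.}
If $m(\gamma)\ge\varepsilon$, then
\begin{equation}\label{eq:translate}
 \gamma S_A\subset S_{2A/\varepsilon}
\end{equation}
for all $A$ that are large in terms of $\gamma$. Indeed, let
$\varphi\le0$ be $\omega$-psh with $\varphi\le-2A/\varepsilon$ on $B$.
As $A\to\infty$, every limit of the functions $\varepsilon\varphi/2A$ is
psh or identically $-\infty$, and is at most $u_B$. By Hartogs' lemma,
$\varphi\le-A$ on $\gamma B$ for large $A$, uniformly in $\varphi$.
Applying the definition of $S_A$ to $\varphi\circ\gamma$ proves
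\eqref{eq:translate}.

Let $F$ be a finite subset of $\{m\ge\varepsilon\}$, and let $G$ be as in
Lemma~\ref{lem:product}. Apply \eqref{eq:translate} first to the elements
of $G$ and then to those of $F$. For large $A$, this gives
$FGS_A\subset S_{CA/\varepsilon}$, with $C$ independent of $F$ and
$\varepsilon$. For $A$ as in \eqref{eq:peaks}, Lemma~\ref{lem:product}
yields $|F|^{1/3}\lesssim\varepsilon^{-n-1}$.
\end{proof}

\subsection{The rank and the Shafarevich dimension}

We recall the Shafarevich map \cite{campana1994,kollar}. Over a dense
Zariski open subset of $X$, the manifold $M$ has a proper holomorphic
submersion with connected fibers onto a manifold of dimension $d(M)$.
Through a very general point, every compact irreducible analytic subset
of $M$ is contained in a fiber.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Theorem~\ref{thm:complex} and Proposition~\ref{prop:leaves} prove the
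assertions for arbitrary groups. Psh functions are constant on the fibers
of the Shafarevich map, so $e(M)\le d(M)$.

For the reverse inequality, put $u_\gamma=u_B\circ\gamma$. The functions
$u_\gamma/m(\gamma)$ are nonpositive and psh, with maximum $-1$ on
$\overline B$. They form a relatively compact family. Skoda's uniform
integrability theorem \cite{gz} gives
\[
 \bigl|\{y\in B:u_\gamma(y)=-1\}\bigr|\le Ce^{-c/m(\gamma)}.
\]
By Proposition~\ref{prop:decay}, these numbers are summable over
$\Gamma$. Hence, for almost every $y\in B$, the equality $u_\gamma(y)=-1$
holds for only finitely many $\gamma$. By translation, the same is true
for almost every $y\in M$.

Apply Proposition~\ref{prop:leaves} with $\mathcal U=\{u_\gamma\}$, and
let $Z$ be the resulting analytic set through such a point $y$. If $Z$
meets $\gamma^{-1}B$, then $u_\gamma=-1$ on $Z$. Thus $Z$ meets only
finitely many translates of $B$. As these translates cover $M$ and $Z$ is
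closed, $Z$ is compact. Compact irreducible analytic sets of codimension
$e(M)$ therefore cover a set of positive measure, and $d(M)\le e(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $d=d(M)$; since $\Gamma$ is infinite, $d\ge1$. Let $\sigma$ denote
the Shafarevich map in local coordinates on its base. Every $u\in\PP_0$
equals $\overline u\circ\sigma$ for a psh function $\overline u$. By
Theorems~\ref{thm:structure} and \ref{thm:complex}, the equality
$C_y=\ker d\sigma$ holds on a set $Y$ of positive measure. If $d=n$, then
$Y$ has full measure by Proposition~\ref{prop:full}.

Sobolev functions are differentiable in the $L^1$ sense almost
everywhere. For almost every $y\in Y$, the mean value inequality
therefore gives, in base coordinates centered at $\sigma(y)$,
\[
 \overline u(z)\le\overline u(0)+d\overline u(0)(z)+o(|z|)
 \qquad(u\in\PP_0).
\]
Since $C_y=\ker d\sigma$, every nonzero $z$ satisfies
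$d\overline u(0)(z)<0$ for some $u\in\PP_0$. By compactness of the
sphere, there are $u_1,\ldots,u_m\in\PP_0$ and $c>0$ with
$\min_id\overline u_i(0)(z)\le-c|z|$. Subtract constants, restrict to a
small ball, and rescale the coordinates and the functions. The hypotheses
of Proposition~\ref{prop:schwarz} then hold, and we obtain
\[
 \kappa_M(y,v)\ge c(y)\,|d\sigma(v)|\qquad(v\in T_yM)
\]
with $c(y)>0$. The covering map is an isometry for the Kobayashi--Royden
pseudometrics. This proves (ii), and the first assertion of (i). The
second assertion of (i) is contained in Proposition~\ref{prop:full}.
\end{proof}

\end{document}
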